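\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{lm}{Lemma}[section]
\newtheorem{fact}[lm]{Fact}
\newtheorem{thm}[lm]{Theorem}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\MOD}{\mathsf{MOD}}
\newcommand{\MAJ}{\mathsf{MAJ}}
\newcommand{\GHZ}{\mathsf{GHZ}}
\newcommand{\Had}{\mathsf{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bool}{\{0,1\}}
\newcommand{\gr}[1]{\mathbf{#1}}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Lower bounds for nonuniform automata]{Exponential lower bounds for nonuniform automata\\ over $p$-by-nilpotent groups}
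\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nonuniform automata over extensions of $p$-groups by nilpotent groups correspond to the circuits $\AND_d\circ\MOD_m\circ\MOD_p$ of the Constant Degree Hypothesis. We prove that for every fixed $d$, $m$ and prime $p$ these circuits need size $2^{\Omega(n)}$ to compute majority. If $m$ has only one prime divisor $q$ besides $p$, we show that every symmetric function with subexponential circuits is periodic away from the two ends of the cube. In particular, counting modulo a third prime needs exponential size. We also prove that an automaton of subexponential length over a $p$-by-nilpotent group can solve the word problem of a finite group only if that group is itself $p$-by-nilpotent. The proofs use no complexity assumptions, but they rely on a recent theorem of OpenAI about the asymptotic spectrum of tensors. The Constant Degree Hypothesis itself remains open.
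\end{abstract}

\maketitle

\section{Introduction}

The structure of a finite group decides a great deal about what can be computed with it. The setting for this statement is that of nonuniform deterministic finite automata (NUDFA). A \emph{program} over a finite group $\gr G$, with inputs in $\Sigma^n$, is a sequence of instructions, each of which reads one input letter and turns it into an element of $G$. The input is accepted if the product of these elements lies in a prescribed set. The \emph{length} of the program is the number of its instructions, and a NUDFA is a sequence of programs, one for each $n$.

The two ends of the scale have been understood for a long time. Programs of polynomial length over a nonsolvable group compute all of $\mathsf{NC}^1$ \cite{Bar89}. Programs over a nilpotent group, whatever their length, see only the values of a few polynomials of bounded degree \cite{BST90}. Just above the nilpotent groups lie the \emph{$p$-by-nilpotent} ones, that is, the groups having a normal $p$-subgroup with a nilpotent quotient. Their programs translate into $\AND_d\circ\MOD_m\circ\MOD_p$-circuits. We list the layers starting from the inputs, so such a circuit has conjunctions of fan-in at most $d$, followed by gates counting modulo $m$, followed by one gate counting modulo the prime $p$. The modular gates have arbitrary accepting sets, and the size of a circuit is the number of its gates.

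Barrington, Straubing and Th\'erien \cite{BST90} conjectured that these circuits need exponential size to compute $\AND_n$. This is the Constant Degree Hypothesis (CDH). It has since become the assumption behind several classification theorems. Under CDH and the randomized Exponential Time Hypothesis, the groups with tractable program satisfiability are exactly the $p$-by-nilpotent ones \cite{IKKW22}. Idziak, Kawa{\l}ek and Krzaczkowski \cite{IKK25} carried this over to finite algebras from congruence modular varieties, where the tractable cases again lead to the same circuits.

It has been difficult to show that \emph{anything} natural is hard for this class. Exponential bounds are known for $d=1$ \cite{BST90,KP97,GT00}, for circuits with a restricted bottom layer \cite{GT00,Gro01}, and for symmetric circuits \cite{KW25}. Tomar \cite{Tom26} recently extended the case $d=1$ to some top gates with a composite modulus. For $d=m=2$ the question is close to that of the stabilizer rank of quantum states, for which Liu and Zhou \cite{LZ26} have just proved an exponential bound. For unrestricted circuits with $d\geq3$ the only superpolynomial bounds we know of come from the algorithmic method, and they concern functions in nondeterministic quasipolynomial time \cite{MW18,Wil18}. Our first result gives an exponential bound for all values of the parameters.

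\begin{thm}\label{thm:maj}
Let $p$ be a prime and let $d,m$ be positive integers. Every $\AND_d\circ\MOD_m\circ\MOD_p$-circuit computing the majority of $n$ bits has size $2^{\Omega(n)}$.
\end{thm}

By \cite[Theorem 1.4]{IKK25}, the same bound holds for programs over all the algebras that make up the tractable side of the classification of program satisfiability in that paper.

When $m$ brings in only one new prime we can say much more. Write $|x|$ for the number of ones in $x\in\bool^n$.

\begin{thm}\label{thm:sym}
Let $p\neq q$ be primes, let $m=p^aq^b$ and let $d\geq1$. There is an integer $L$ such that for every $\varepsilon\in(0,\frac12]$ there is $c>0$ with the following property for all large $n$. If a symmetric function $f\colon\bool^n\to\bool$ has an $\AND_d\circ\MOD_m\circ\MOD_p$-circuit of size at most $2^{cn}$, then for some power $P\leq\varepsilon n$ of $p$ the value $f(x)$ depends only on $|x|\bmod q^LP$ throughout the range $\varepsilon n\leq|x|\leq(1-\varepsilon)n$.

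In particular, if $r$ has a prime divisor other than $p$ and $q$, then deciding whether $r$ divides $|x|$ requires size $2^{\Omega(n)}$.
\end{thm}

The third result is about the groups themselves. The \emph{word problem} of a finite group $\gr H$ asks whether a given word in $H^n$ multiplies out to the identity.

\begin{thm}\label{thm:word}
Let $\gr G$ be a finite $p$-by-nilpotent group and let $\gr H$ be a finite group that is not $p$-by-nilpotent. Then programs over $\gr G$ for the word problem of $\gr H$ have length $2^{\Omega(n)}$.
\end{thm}

Every group solves its own word problem in linear length. So a finite group has subexponential automata over some $p$-by-nilpotent group if and only if it is $p$-by-nilpotent itself. For example, no $3$-by-nilpotent group can simulate the alternating group $\gr A_4$.

All three theorems follow from one statement about sums of polynomial phases.

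\begin{thm}\label{thm:phase}
Let $m>1$ be square-free, let $\K$ be an algebraically closed field whose characteristic does not divide $m$, and let $\omega\in\K$ have multiplicative order $m$. For every $d\geq1$ there is $\rho>0$ such that, for every $n$, the function
\[
G_n(x)=\omega^{\sum_{i=1}^n x_{i,1}x_{i,2}\cdots x_{i,2d}}
\]
on $\bool^{2dn}$ is not a linear combination of fewer than $2^{\rho n}$ functions $\omega^{P(x)}$ with $P\in\Z_m[x]$ of degree at most $d$.
\end{thm}

We should be clear about two limitations. First, we do not prove CDH. The function $\AND_n$ is constant in the range described by Theorem \ref{thm:sym}, and our method says nothing about it. Even for $d=m=2$ over the complex numbers, the best bound we know for $\AND_n$ is the $\Omega(n^2/\log n)$ of Sinha and Lovitz \cite{SL26}. Second, the proof of Theorem \ref{thm:phase} uses a theorem from the preprint \cite{OAI26}, which we state as Theorem \ref{thm:price} and do not reprove. The four theorems above all depend on it.

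That theorem assigns a price to a tensor whose legs are placed in Euclidean space. The price is additive under tensor products, and a sum of few tensors costs little more than its most expensive summand. Planar prices were used for lower bounds in \cite{LZ26,Tom26}, and we take the general strategy from there. What is new here is an induction on the degree, which uses one more dimension at each step. Suppose that for some placement the phases of degree $k$ can cost more than those of degree $k-1$. We take a nearly most expensive phase of degree $k$ and put next to it two registers that almost touch but interact at a positive price. An exact identity turns this product into one phase of degree $2k$, in which the two registers no longer interact, plus cheaper terms. The new phase must therefore cost more than any phase of degree $k$ can. The identity is in the spirit of the probabilistic rank of Alman and Williams \cite{AW17}.

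\section{Preliminaries}\label{sec:prelim}

Let $m$, $\K$ and $\omega$ be as in Theorem \ref{thm:phase}. For a prime $q\mid m$ put $\omega_q=\omega^{m/q}$. Logarithms are binary, and $[\varphi]$ is $1$ if the statement $\varphi$ holds and $0$ otherwise.

For $f\colon\bool^n\to\K$ let $R_d(f)$ be the least number of functions $\omega^P$, with $P\in\Z_m[x]$ of degree at most $d$, whose span contains $f$. Clearly
\[
R_d(f+g)\leq R_d(f)+R_d(g)\qquad\text{and}\qquad R_d(fg)\leq R_d(f)R_d(g).
\]
If $f'$ arises from $f$ by substituting for its variables Boolean functions that are represented modulo $m$ by polynomials of degree at most $e$, then $R_{de}(f')\leq R_d(f)$. In particular, fixing variables does not increase $R_d$. Since $x=(\omega^x-1)/(\omega-1)$ on $\bool$, a function of boundedly many bits has bounded $R_1$. For a prime $q\mid m$ and a polynomial $Q$ of degree at most $d$ we have
\begin{equation}\label{eq:indicator}
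[Q\equiv c \bmod q]=\frac1q\sum_{j\in\F_q}\omega_q^{j(Q-c)},
\end{equation}
so this indicator has $R_d\leq q$.

The next two facts are standard, compare \cite{BST90,IKKW22}. In both of them $\K=\overline{\F}_p$.

\begin{fact}\label{fact:circuit}
Fix $p$, $m_0$ and $d_0$. Let $m$ be the product of the primes other than $p$ that divide $m_0$, or any prime other than $p$ if there are none. Every function $f$ of $n$ bits with an $\AND_{d_0}\circ\MOD_{m_0}\circ\MOD_p$-circuit of size $s$ satisfies $R_{d_0m_0}(f)\leq(sn)^{O(1)}$.
\end{fact}

\begin{proof}
Let $\Sigma$ be the integer sum entering a $\MOD_{m_0}$-gate. By Lucas's theorem, $\Sigma\bmod m_0$ is determined by the residues $\binom{\Sigma}{q^i}\bmod q$ with $q$ prime and $q^{i+1}\mid m_0$. Each of them is a polynomial $Q$ of degree at most $d_0m_0$ in the inputs. So the gate is a combination of boundedly many products of boundedly many indicators $[Q\equiv c\bmod q]$. For $q\neq p$ we apply \eqref{eq:indicator}. For $q=p$ the indicator equals $1-(Q-c)^{p-1}$, which has $n^{O(1)}$ monomials of bounded degree. Finally, the output gate is a polynomial of degree less than $p$ in a linear combination of at most $s$ such gates.
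\end{proof}

\begin{fact}\label{fact:program}
Let $\gr G$ be $p$-by-nilpotent. There are $d$, $t$ and a square-free $m>1$ prime to $p$ such that every function $f$ computed by a Boolean program of length $\ell$ over $\gr G$ has $R_d(f)=O(\ell^t)$.
\end{fact}

\begin{proof}
Write $\gr G=\gr P\rtimes\gr N$, where $\gr P$ is the Sylow $p$-subgroup and $\gr N$ is nilpotent. Let $m$ be the product of the primes dividing $|N|$, or any prime other than $p$ if $\gr N$ is trivial. The kernel $J$ of $\F_p[\gr G]\to\F_p[\gr N]$ satisfies $J^t=0$ for some $t$. Write the value of the $j$-th instruction as $h_j+\nu_j$ with $h_j\in N$ and $\nu_j\in J$, and expand the product. Only $O(\ell^t)$ terms survive. Each of them is determined by fewer than $t$ input bits and by the values of at most $t$ programs over $\gr N$. As $f$ is a linear functional of the product, it remains to bound $R_d$ for the event that a program over $\gr N$ takes a given value.

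Consider one Sylow subgroup $\gr N_q$ of $\gr N$ and expand $\prod_j(1+(h_j-1))$ in $\F_q[\gr N_q]$. The augmentation ideal is nilpotent, so the coefficient of each group element is a polynomial of bounded degree over $\F_q$. Now apply \eqref{eq:indicator} and multiply over $q$.
\end{proof}

It will be convenient to have a version of Theorem \ref{thm:phase} that is uniform in the base of the exponential.

\begin{lm}\label{lm:uniform}
For every $d$ there is a function $g\colon\bool^L\to\bool$, for some $L$, such that
\[
R_d\bigl(\lambda^{g(y_1)+\dots+g(y_n)}\bigr)\geq2^n
\]
for all $n$ and all $\lambda\in\K\setminus\{0,1\}$. Here the $y_i$ are disjoint blocks of $L$ variables.
\end{lm}

\begin{proof}
Choose $k$ with $2^{\rho k}\geq2(m+1)$ and put $g_j=[G_k=\omega^j]$ for $j\in\Z_m$. Using selector bits, choose $g$ so that each $g_j$ and the constant $0$ are restrictions of $g$. We have $G_k=\sum_j\omega^jg_j$ and $g_j=(\lambda^{g_j}-1)/(\lambda-1)$. Hence $G_k$ is a linear combination of $m+1$ restrictions of $\lambda^g$. It follows that $G_{kn}$ is a combination of $(m+1)^n$ restrictions of $\lambda^{g(y_1)+\dots+g(y_n)}$, and Theorem \ref{thm:phase} gives the claim.
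\end{proof}

The next three sections derive Theorems \ref{thm:maj}--\ref{thm:word}, working over $\K=\overline{\F}_p$. Theorem \ref{thm:phase} is proved in Sections \ref{sec:notation}--\ref{sec:hard}.

\section{Majority}

We need Boolean functions whose degree modulo $m$ is much smaller than their degree over the integers. We obtain them by iterated composition, as in \cite{NS94}.

\begin{proof}[Proof of Theorem \ref{thm:maj}]
By Fact \ref{fact:circuit} it suffices to show that $R_d(\MAJ_n)\geq2^{\Omega(n)}$ for every $d$ and every square-free $m>1$ prime to $p$.

Let $h_1$ be the indicator of some $m$ points of even weight in $\bool^{m+1}$. In its multilinear expansion over $\Z$ the product of all variables has coefficient $\pm m$. Thus $h_1$ has degree at most $m$ modulo $m$. Let $h_{t+1}$ arise from $h_1$ by substituting copies of $h_t$ on disjoint sets of variables. Then $h_t$ has $K=(m+1)^t$ variables and degree at most $m^t$ modulo $m$. Over $\Z$ the product of all its variables has a coefficient $c\neq0$. Put $D=dm^t$ and fix $t$ so large that $K\geq2D$.

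Let $y_S$ be the tuple $y$ with the entries outside $S$ replaced by $0$. M\"obius inversion gives
\[
c\cdot y_1\cdots y_K=\sum_{S\subseteq\{1,\dots,K\}}(-1)^{K-|S|}h_t(y_S).
\]
Choose $\lambda\in\K$ with $\lambda^c=\omega$. Up to a scalar, $\omega^{y_1\cdots y_K}$ is obtained from $\lambda^{|x|}$, with $x\in\bool^{2^K}$, by substituting the functions $h_t(y_S)$ or $1-h_t(y_S)$ for the variables. Do this in $n$ disjoint blocks, and set $K-2D$ variables of each block to $1$. Theorem \ref{thm:phase} for the degree $D$ then shows that $\lambda^{|x|}$ on $2^Kn$ variables has $R_d\geq2^{\rho n}$.

Finally, every symmetric function of $k$ bits is a linear combination of $k+1$ threshold functions. Each of these is a restriction of $\MAJ_n$ whenever $n\geq2k+1$.
\end{proof}

\section{Modular counting}

In this section the modulus in the definition of $R_d$ is a prime $q\neq p$.

\begin{lm}\label{lm:lambda}
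For every $d$ there are $L$ and $B$ such that, for every nonzero $\lambda\in\K$ with $\lambda^{q^L}\neq1$, the function $\lambda^{|x|}$ on $k$ variables has $R_d\geq2^{\lfloor k/B\rfloor}$.
\end{lm}

\begin{proof}
Take $g\colon\bool^L\to\bool$ from Lemma \ref{lm:uniform} for the degree $d(q-1)$. Viewing $\bool^L$ as a subset of $\F_q^L$, we have the following identity over $\Z$:
\[
q^Lg(y)=\sum_{a\in g^{-1}(1)}\ \sum_{v\in\F_q^L}\bigl([v\cdot(y-a)=0]-[v\cdot(y-a)=1]\bigr).
\]
Indeed, the inner sum is $q^L$ for $y=a$ and $0$ otherwise. Each indicator here, as well as its negation, has degree at most $q-1$ over $\F_q$. So, up to a scalar, $(\lambda^{q^L})^{g}$ is obtained from $\lambda^{|x|}$ on $B=2(2q)^L$ variables by a substitution of degree at most $q-1$. Now apply Lemma \ref{lm:uniform} with $\lfloor k/B\rfloor$ blocks.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
Take $L$ and $B$ from Lemma \ref{lm:lambda} for the degree supplied by Fact \ref{fact:circuit}, which we again call $d$. Let $a_j$ be the value of $f$ at weight $j$ and put $k=\lfloor\varepsilon n/p\rfloor$, so that $4k\leq n$. For $0\leq j\leq n-k$ the window $(a_j,\dots,a_{j+k})$ describes a restriction of $f$ to $k$ variables. If $c$ is small and $n$ is large, then $(n+1)R_d(f)<2^{\lfloor k/B\rfloor}$. Hence:
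\begin{equation}\label{eq:windows}
\text{if $\lambda\neq0$ and $(1,\lambda,\dots,\lambda^k)$ is in the span of the windows, then $\lambda^{q^L}=1$.}
\end{equation}
In particular the windows do not span $\K^{k+1}$. So there is a nonzero polynomial $A=\sum_{i\leq k}A_iX^i$ with $\sum_iA_ia_{j+i}=0$ for $0\leq j\leq n-k$. Divide $A$ by the largest possible power of $X$. The resulting recurrence shows that, for $k\leq j\leq n-k$, the numbers $a_j$ agree with a two-sided linear recurrent sequence $(b_j)_{j\in\Z}$. Its minimal polynomial $M$ has degree at most $k$, and $M(0)\neq0$.

Let $\lambda$ be a root of $M$. Applying $M/(X-\lambda)$ to $(b_j)$, with $X$ acting as the shift, gives a nonzero multiple of $(\lambda^j)$. So $(1,\lambda,\dots,\lambda^k)$ is a combination of the windows starting at $k,\dots,2k-1$, and \eqref{eq:windows} gives $\lambda^{q^L}=1$. Let $P$ be the least power of $p$ with $P\geq k$. Then $P\leq\varepsilon n$ and $M$ divides $(X^{q^L}-1)^P=X^{q^LP}-1$. Thus $(b_j)$ has period $q^LP$.

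For the last assertion take $\varepsilon$ with $(q^L+2)\varepsilon<1$. For large $n$ the range of weights then contains a multiple $j$ of $r$ together with $j+q^LP$. A small circuit would force $r\mid q^LP$.
\end{proof}

\section{Word problems}

\begin{proof}[Proof of Theorem \ref{thm:word}]
Take $d$, $t$ and $m$ from Fact \ref{fact:program}, and $g\colon\bool^L\to\bool$ from Lemma \ref{lm:uniform}.

If $\gr H$ had a normal $q$-complement for every prime $q\neq p$, their intersection would be a normal $p$-subgroup with a nilpotent quotient. So some $q\neq p$ has no such complement. By the normal complement theorem of Frobenius \cite[Chapter 5]{Isa08}, there are a $q$-subgroup $\gr Q$ and an element $h$ of order prime to $q$ that normalizes $\gr Q$ without centralizing it. Then $h$ acts nontrivially on the $\F_q$-space $V=\gr Q/\Phi(\gr Q)$, and $h-1$ is invertible on the nonzero subspace $V_0=(h-1)V$ \cite[Chapters 3 and 4]{Isa08}. Fix a nonzero $v\in V_0$.

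For $a,y\in\bool^L$ the operator $\prod_j(h^{y_j}-h^{1-a_j})$ is $\pm(h-1)^L$ if $y=a$, and is $0$ otherwise. Apply it to a suitable vector of $V_0$, sum over $a\in g^{-1}(1)$ and expand. This gives vectors $v_S\in V$ with
\[
g(y)\,v=\sum_{S\subseteq\{1,\dots,L\}}h^{\sum_{j\in S}y_j}\,v_S .
\]
Lift each $v_S$ to $Q$ and realize the action of $h$ by conjugation. We obtain a word over $H$, each letter of which depends on at most one bit of $y$. Its value lies in $Q$ and has image $g(y)v$ in $V$. Concatenating $n$ copies gives a word of length $O(n)$ whose value determines $g(y_1)+\dots+g(y_n)$ modulo $q$.

Let $\lambda\in\K$ have order $q$. Then $\lambda^{g(y_1)+\dots+g(y_n)}$ is a linear combination of the $|Q|$ indicators of the possible values of this word. After we append one letter, each indicator is an instance of the word problem of $\gr H$, and it can be padded by identities to any greater length. A program of length $\ell$ over $\gr G$ for this word problem yields a Boolean program of length $\ell$ for each indicator. Hence $2^n\leq|Q|\cdot O(\ell^t)$.
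\end{proof}

\section{Notation}\label{sec:notation}

From now on $\K$ is again any field as in Theorem \ref{thm:phase}.

\subsection*{Placed tensors}
A \emph{placed tensor} has finitely many \emph{legs}. Each leg carries a finite-dimensional vector space over $\K$ and has a position in $\R^D$, and the tensor is an element of the tensor product of these spaces. Several legs may have the same position. We write $T'\leq T$ if $T'$ is obtained by applying, at every point separately, a linear map from the product of the spaces of $T$ at that point to the product of the spaces of $T'$ at that point. An empty product is $\K$. Such maps are called \emph{local}.

Let $A\subseteq\R^D$ be finite and nonempty, and let $z$ belong to a finite alphabet $\Gamma$. By $\ket z_A$ we mean the product of copies of the basis vector $\ket z\in\K^\Gamma$, one at each point of $A$. We then say that $z$ is \emph{held} on $A$. Put
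\[
\GHZ(A,N)=\sum_{z=1}^N\ket z_A .
\]
For $|A|=2$ this tensor is called a \emph{wire}. By local maps one can compute any function of the values held at one point, or multiply the tensor by such a function. One can also \emph{erase} a copy, by sending every basis vector to $1$.

\subsection*{Mean width}
For a standard Gaussian vector $\gamma$ in $\R^D$ put
\[
w(A)=\sqrt{\pi/2}\cdot\mathbb E\Bigl(\max_{a\in A}\langle\gamma,a\rangle-\min_{a\in A}\langle\gamma,a\rangle\Bigr).
\]
This number depends only on $\conv A$. It satisfies
\[
w(\{a,b\})=\|a-b\|,\qquad w(A+B)=w(A)+w(B),\qquad w(tA)=|t|\,w(A),
\]
and $w(A\cup\{b\})>w(A)$ whenever $b\notin\conv A$.

\subsection*{Prices}
The following theorem collects the properties of Euclidean spectral prices that we need from \cite[Theorem 1.2, Proposition 3.3, Lemma 5.1 and Theorem 5.3]{OAI26}. See \cite[Section 2.2]{Tom26} for an account of these results. They belong to Strassen's theory of asymptotic spectra \cite{Str88}, and (P1)--(P3) hold for the logarithm of any spectral point.

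\begin{thm}[OpenAI]\label{thm:price}
For every algebraically closed field and every $D$ there is a function $\pr$ from nonzero placed tensors in $\R^D$ to nonnegative reals, extended by $\pr(0)=-\infty$, with the following properties.
\begin{itemize}
\item[(P1)] If $T'\leq T$ then $\pr(T')\leq\pr(T)$.
\item[(P2)] $\pr(T\otimes T')=\pr(T)+\pr(T')$.
\item[(P3)] For every finite $V\subseteq\R^D$ there is $C_V$ such that $\pr(T+T')\leq\max(\pr(T),\pr(T'))+C_V$ whenever $T$ and $T'$ have the same legs, all placed in $V$.
\item[(P4)] For a fixed tensor, $\pr$ is a jointly convex function of the positions of its legs.
\item[(P5)] $\pr(\GHZ(A,N))=w(A)\log N$.
\end{itemize}
\end{thm}

We fix such a function for $D=d$ and call $\pr(T)$ the \emph{price} of $T$.

\section{Useful facts about prices}\label{sec:facts}

A leg of dimension $N$ can be moved from $a$ to $b$ by contracting it with a wire. By (P1), (P2) and (P5), this raises the price by at most $\|a-b\|\log N$. We call this operation \emph{sending} the leg. A nonzero tensor placed at a single point has price $0$.

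\begin{fact}\label{fact:basic}
\leavevmode
\begin{enumerate}
\item Translating all legs by the same vector does not change the price.
\item If $z$ is held on $A$, then adding a copy of $z$ at a point of $\conv A$ does not raise the price.
\end{enumerate}
\end{fact}

\begin{proof}
Along a line of translations the price is convex by (P4). It is also bounded, since the tensor can be prepared at the position of one leg and the other legs can be sent out from there. Hence it is constant. For (2), a new copy placed at a point of $A$ is obtained by a local map. Now apply (P4) to the position of the new copy.
\end{proof}

The next lemma gives the price of holding a value from both sides.

\begin{lm}\label{lm:label}
Let $T=\sum_{z\in\Gamma}\ket z_A\otimes T_z$, where all the $T_z$ have the same legs.
\begin{enumerate}
\item If these legs lie in $\conv A$, then $\pr(T)\leq w(A)\log|\Gamma|+\max_z\pr(T_z)$.
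\item If $U\leq T_z$ for every $z$, then $\pr(T)\geq w(A)\log|\Gamma|+\pr(U)$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) Extra copies can be erased, so we may assume that $A$ contains the positions of all legs. Split $T^{\otimes t}$ into at most $(t+1)^{|\Gamma|}$ summands according to the numbers $t_z$ of occurrences of the letters in the sequence $(z_1,\dots,z_t)$. Each summand is obtained by local maps from
\[
\GHZ(A,|\Gamma|^t)\otimes\bigotimes_zT_z^{\otimes t_z}.
\]
Indeed, every point reads the sequence, discards it if its letter counts are wrong, and otherwise arranges its tensor factors in the order that the sequence prescribes. By (P3),
\[
t\pr(T)\leq t\,w(A)\log|\Gamma|+t\max_z\pr(T_z)+O(\log t).
\]
Let $t$ tend to infinity.

(2) Choose a finite set $C\ni0$ such that $\conv(A+C)$ contains all legs of the $T_z$ and of $U$. Let $\varphi(t)$ be the price of $\sum_z\ket z\otimes T_z$ when there is one copy of $z$ at $a+tc$ for each pair $(a,c)\in A\times C$. The function $\varphi$ is convex and $\varphi(0)=\pr(T)$.

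Fix $a_0\in A$. Take $T\otimes\GHZ(a_0+tC,|\Gamma|)$ and force the two values held at $a_0$ to be equal. Then send copies from each point $a_0+tc$ to the points $a+tc$. The cost of sending does not depend on $t$, so $\varphi(t)\leq t\,w(C)\log|\Gamma|+O(1)$ as $t\to\infty$. Convexity now gives
\[
\varphi(1)\leq\pr(T)+w(C)\log|\Gamma|.
\]
On the other hand, at $t=1$ Fact \ref{fact:basic} lets us add a copy of $z$ next to every leg. Each point can then apply its part of the maps taking $T_z$ to $U$. Thus $\varphi(1)\geq w(A+C)\log|\Gamma|+\pr(U)$. Since $w(A+C)=w(A)+w(C)$, we are done.
\end{proof}

A sum of $s$ tensors is obtained from $\sum_i\ket i_V\otimes T_i$ by erasing $i$. So if all legs lie in the finite set $V$, then
\begin{equation}\label{eq:sum}
\pr(T_1+\dots+T_s)\leq\max_i\pr(T_i)+w(V)\log s.
\end{equation}

We now turn to the price of an interaction. For a prime $q\mid m$ and finite sets $X,Y$ put
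\[
\Had(X,Y)=\sum_{x,y\in\F_q}\omega_q^{xy}\,\ket x_X\ket y_Y,
\qquad
h(X,Y)=\frac{\pr(\Had(X,Y))}{\log q}.
\]
We shall need $h(X,Y)>w(X)+w(Y)$ for two parallel boxes, however small the distance between them. For two opposite sides of a rectangle the exact value is known, see \cite[Sections 1.4 and 2.2]{Tom26}. To treat boxes of any dimension we move the edges of one box to the other, one at a time.

\begin{lm}\label{lm:transfer}
For all $X$, $Y$ and every vector $u$ we have $h(X+\{0,u\},Y)\geq h(X,Y+\{-u,0\})$.
\end{lm}

\begin{proof}
Call the two sides $h_1$ and $h_2$. In this proof all prices are divided by $\log q$. Take $J$ translates of the first tensor. In the $j$-th one, $x_j$ is held on $X+\{ju,(j+1)u\}$ and $y_j$ on $Y+ju$, for $1\leq j\leq J$. Add independent values $t_j\in\F_q$ held on $Y+\{(j-1)u,ju\}$, for $1\leq j\leq J+1$. The resulting tensor $T$ has price
\[
Jh_1+(J+1)\bigl(w(Y)+\|u\|\bigr).
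\]

Every point of $Y+ju$ holds $y_j$, $t_j$ and $t_{j+1}$. So we may locally replace $y_j$ by $r_j=y_j-t_j+t_{j+1}$. The exponent of $\omega_q$ becomes $\sum_jx_j(r_j+t_j-t_{j+1})$. When $r_j$ is fixed, the factor $\omega_q^{x_jr_j}$ can be removed locally. Applying Lemma \ref{lm:label}(2) to $r_1,\dots,r_J$ in turn gives
\[
\pr(T)\geq Jw(Y)+\pr(U),
\]
where $U$ holds the $x_j$ and the $t_j$ as before and has exponent $\sum_jx_j(t_j-t_{j+1})$.

In $U$ restrict $t_1$ and $t_{J+1}$ to $0$. Summation by parts turns the exponent into $\sum_{j=2}^Jv_jt_j$, where $v_j=x_j-x_{j-1}$. Compute $v_j$ at every point of $X+ju$. Fix $a\in X$ and erase all copies of the $x_j$, except for $x_1$ at $a+u$ and $x_J$ at $a+(J+1)u$. As $x_1,v_2,\dots,v_J$ range independently over $\F_q$, these two legs carry
\[
\sum_{x_1}\ket{x_1}\ket{x_1+v_2+\dots+v_J}.
\]
Mutually inverse Fourier transforms at the two legs turn this into a nonzero multiple of
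\[
\sum_{s\in\F_q}\omega_q^{-s(v_2+\dots+v_J)}\ket s\ket s .
\]
Thus $s$ is held on two points at distance $J\|u\|$. For fixed $s$ the new factor can be removed locally, and what remains is a product of $J-1$ translates of $\Had(X,Y+\{-u,0\})$. By Lemma \ref{lm:label}(2),
\[
\pr(U)\geq J\|u\|+(J-1)h_2.
\]
Altogether $Jh_1+w(Y)+\|u\|\geq(J-1)h_2$, and we let $J$ tend to infinity.
\end{proof}

\begin{lm}\label{lm:box}
Let $X$ be the vertex set of a box and let $\conv Y$ be disjoint from $\conv X$. Then $h(X,Y)>w(X)+w(Y)$.
\end{lm}

\begin{proof}
Write $X=a+\{0,u_1\}+\dots+\{0,u_k\}$. Using Lemma \ref{lm:transfer} $k$ times and translating by $-a$, we get $h(X,Y)\geq h(\{0\},Y-X)$. A Fourier transform at $0$ turns $\Had(\{0\},Y-X)$ into $\GHZ((Y-X)\cup\{0\},q)$. Since $0\notin\conv(Y-X)$, the width of this set exceeds $w(Y-X)=w(X)+w(Y)$.
\end{proof}

\section{Sums of phases -- hardness}\label{sec:hard}

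A \emph{layout} consists of finitely many \emph{registers} and a nonempty family of sets of registers, called \emph{scopes}. Register $i$ has a finite nonempty set of sites $A_i\subseteq\R^d$ and a positive integer size $\ell_i$. At \emph{scale} $n$ its content $x_i$ consists of $\ell_in$ \emph{digits} from $\Z_m$. With a function $f$ of all the digits we associate a tensor and its \emph{excess}:
\[
\langle f\rangle=\sum_xf(x)\bigotimes_i\ket{x_i}_{A_i},
\qquad
\exc(f)=\pr\langle f\rangle-\pr\langle1\rangle .
\]
Excess is additive for products of functions of disjoint sets of digits, and \eqref{eq:sum} holds for it too. Multiplying $f$ by a function of one register does not raise it.

A \emph{$k$-phase} is a product of functions with values in $\{1,\omega,\dots,\omega^{m-1}\}$, each of which depends on at most $k$ digits, all taken from the registers of one scope. Let $e_k$ be the supremum of $\exc(\psi)/n$ over all scales $n$ and all $k$-phases $\psi$. It is finite, because we can send a copy of every digit to one point, multiply by $\psi$ there, and erase these copies. Also $0\leq e_1\leq e_2\leq\cdots$. We say that the layout \emph{jumps at $k$} if $e_k>e_{k-1}$.

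\begin{lm}\label{lm:step}
Suppose that a layout with sites in $\R^{D}\times\{0\}$, where $D<d$, jumps at some $k\geq2$. Then there is a layout with sites in $\R^{D+1}\times\{0\}$ for which $e_{2k}>e_k$.
\end{lm}

\begin{proof}
Below, $e_k$ and $e_{k-1}$ refer to the given layout, and $\Delta=e_k-e_{k-1}>0$. Let $Q$ be the vertex set of a box in $\R^D$ that contains all its sites, and let $u$ be the $(D+1)$-st unit vector. We add two registers $z$ and $z'$ with the sites $Q+\tau u$ and $Q-\tau u$, where $\tau\in[0,1]$ is still to be chosen. The new scopes are $S\cup\{z\}$ and $S\cup\{z'\}$ for the old scopes $S$. Thus no scope contains both new registers.

For the time being we do not fix the sizes of $z$ and $z'$. The old registers are taken at scale $n$, while $z$ and $z'$ have an arbitrary common number $N$ of digits. Call a $k$-phase \emph{tame} if it can be written so that each factor depends on at most $k-1$ old digits.

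We first show that there is a constant $C$, independent of $n$, $N$ and $\tau$, such that
\begin{align}
\exc(\psi)&\leq Cn&&\text{for every $k$-phase $\psi$,}\label{eq:bounded}\\
\exc(\psi)&\leq(e_{k-1}+C\tau)n&&\text{for every tame $\psi$.}\label{eq:tame}
\end{align}
Every $k$-phase has the form $f(x,z)f'(x,z')$, where $x$ stands for the old digits. To apply it, send a copy of $x$ to one site of $z$ and to one site of $z'$. This proves \eqref{eq:bounded}.

Now let $\psi$ be tame. At $\tau=0$ the pair $(z,z')$ is held on $Q$, and $\conv Q$ contains all old sites. For each value of this pair, $\psi$ is a $(k-1)$-phase of the old layout. So Lemma \ref{lm:label}(1) gives $\exc(\psi)\leq e_{k-1}n$. At $\tau=1$ we have \eqref{eq:bounded}. As a function of $\tau$, the price of $\langle\psi\rangle$ is convex by (P4) and the price of $\langle1\rangle$ is constant. This proves \eqref{eq:tame}.

Fix $\tau\in(0,1]$ with $C\tau\leq\Delta/2$ and let $V$ be the set of all sites, old and new. Let $E$ be the supremum of $\exc(\psi)/n$ over all $n$, all $N$ and all $k$-phases $\psi$. Then $e_k\leq E\leq C$, and every tame phase has excess at most $(E-\Delta/2)n$. Our goal is a $2k$-phase of excess greater than $En$.

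\medskip
We need a finer measure of how far a phase is from being tame. Let $S$ be an old scope and $q$ a prime divisor of $m$. A \emph{star of type $(S,q)$} is a function $\omega_q^{s}$, where $s$ is a sum of $\F_q$-valued functions of at most $k$ digits from $S$, and one fixed digit, the \emph{centre}, is among the arguments of each summand. Let $M$ be the number of types. For $\beta\geq0$ let $E(\beta)$ be defined like $E$, but using only the products of a tame phase and at most $\beta n$ stars.

Since $m$ is square-free, each factor of a $k$-phase that depends on $k$ old digits splits into factors with values of prime order. Group these by their type and by one of their digits. This shows that $E(\beta_0)=E$ for $\beta_0=M\sum_i\ell_i$.

On the other hand, substituting a constant for the centre of a star makes it tame. So a phase with at most $\beta n$ stars is a sum of at most $m^{\beta n}$ tame phases, each multiplied by the indicator of one assignment to the centres. These indicators can be applied locally, and \eqref{eq:sum} gives
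\[
E(\beta)\leq E-\Delta/2+\beta\,w(V)\log m .
\]
Put $\theta=1-\frac1{2mM}$. The last bound is less than $E$ for small $\beta$. Hence among $\beta_0,\theta\beta_0,\theta^2\beta_0,\dots$ there is a number $\beta>0$ with
\begin{equation}\label{eq:threshold}
E(\beta)=E\qquad\text{and}\qquad E(\theta\beta)=E-\eta\ \text{ for some }\eta>0 .
\end{equation}

Next we choose the remaining constants. Take one digit $y$ of $z$ and one digit $y'$ of $z'$. For a prime $q\mid m$ let $\kappa_q$ be the excess of $\omega_q^{yy'}$. Since $\Z_m\cong\F_q\times\Z_{m/q}$, we have
\[
\kappa_q=\bigl(h(Q+\tau u,Q-\tau u)-2w(Q)\bigr)\log q,
\]
which is positive by Lemma \ref{lm:box}. Let $\kappa=\min_q\kappa_q$. Choose a rational $\delta>0$ with
\begin{equation}\label{eq:delta}
2\delta\,w(V)\log m\leq\frac\eta4
\qquad\text{and}\qquad
2\delta\ln m<\frac{\theta\beta}{8mM},
\end{equation}
and put $\varepsilon=\min(\eta/4,\kappa\delta/2)$.

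By \eqref{eq:threshold} there is a product $\psi$ of a tame phase and $b\leq\beta n$ stars such that $\exc(\psi)\geq(E-\varepsilon)n$. Replacing $\psi$ by a product of disjoint copies, we may assume that $n$ is as large as we like and that $t=\delta n$ is an integer. Since $\varepsilon<\eta$, we have $b>\theta\beta n$. Some type $(S,q)$ occurs $b'\geq b/M$ times among the stars. Write these stars as $\omega_q^{s_1},\dots,\omega_q^{s_{b'}}$.

\medskip
We claim that there is a linear map $\Lambda\colon\F_q^{2t}\to\F_q^{b'}$ such that
\begin{equation}\label{eq:code}
\text{for every $a\neq0$, at least $b'/(2q)$ coordinates of $\Lambda a$ are equal to $-1$.}
\end{equation}
Indeed, for a random $\Lambda$ and a fixed $a\neq0$ the vector $\Lambda a$ is uniformly distributed. By Chernoff's bound it fails the condition with probability at most $\exp(-b'/(8q))$. The second inequality in \eqref{eq:delta} makes the union bound over $a$ less than $1$.

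Put $(\xi_1,\xi_2)=\xi=\Lambda^{\mathsf T}(s_1,\dots,s_{b'})$. Here $\xi_1$ and $\xi_2$ are $\F_q^t$-valued functions of the old digits. For $a=(a_1,a_2)\in\F_q^t\times\F_q^t$ let
\[
\psi_a=\psi\cdot\omega_q^{a\cdot\xi}.
\]
Passing from $\psi$ to $\psi_a$ multiplies each exponent $s_j$ by $1+(\Lambda a)_j$. For $a\neq0$ this removes at least $b'/(2q)\geq b/(2mM)$ stars, by \eqref{eq:code}, and the others remain stars. So at most $\theta\beta n$ stars are left, and
\begin{equation}\label{eq:cheap}
\exc(\psi_a)\leq(E-\eta)n\qquad\text{for all }a\neq0 .
\end{equation}

Now add $t$ fresh digits to each of $z$ and $z'$, and denote their residues modulo $q$ by $y,y'\in\F_q^t$. Put
\[
\chi_a=\omega_q^{-(y-a_1)\cdot(y'-a_2)},
\qquad
\Theta=\psi\cdot\omega_q^{\,y\cdot\xi_1+y'\cdot\xi_2+\xi_1\cdot\xi_2}.
\]
Up to local changes of variables, each $\chi_a$ is a product of $t$ copies of the function that defines $\kappa_q$. So its excess is $\kappa_qt$. Each coordinate of $\xi$ is a sum of functions of at most $k$ digits from $S$, and $\Theta$ has no factor that joins $z$ with $z'$. Hence $\Theta$ is a $2k$-phase. The two are related by the identity
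\begin{equation}\label{eq:identity}
\sum_{a}\psi_a\chi_a=q^t\,\Theta .
\end{equation}
To check it, substitute $a_1=y+v$ and $a_2=y'+v'$. The left side becomes
\[
\psi\cdot\omega_q^{y\cdot\xi_1+y'\cdot\xi_2}\sum_{v,v'}\omega_q^{v\cdot\xi_1+v'\cdot\xi_2-v\cdot v'},
\]
and the sum over $v$ equals $q^t[v'=\xi_1]$.

Let $\Xi$ be the sum of the terms with $a\neq0$ in \eqref{eq:identity}, so that $\psi\chi_0=q^t\Theta-\Xi$. From \eqref{eq:sum}, \eqref{eq:cheap} and \eqref{eq:delta} we get
\[
\exc(\Xi)\leq(E-\eta)n+\kappa_qt+2t\,w(V)\log q\leq\bigl(E-\tfrac34\eta\bigr)n+\kappa_qt .
\]
On the other hand, \eqref{eq:sum} for two summands gives
\[
(E-\varepsilon)n+\kappa_qt\leq\exc(\psi\chi_0)\leq\max\bigl(\exc(\Theta),\exc(\Xi)\bigr)+w(V).
\]
As $\varepsilon\leq\eta/4$, for large $n$ the maximum cannot be attained by $\Xi$. Therefore, for large $n$,
\[
\exc(\Theta)\geq(E-\varepsilon+\kappa\delta)n-w(V)>En .
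\]

Finally we fix the sizes. Let the old registers have sizes $\ell_in$ and let the new ones have size $N+t$, so that $\Theta$ is a $2k$-phase at scale $1$. By the definition of $E$, every $k$-phase of this layout at scale $j$ has excess at most $Enj$. So in the new layout $e_k\leq En<\exc(\Theta)\leq e_{2k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phase}]
Start with two registers of size $1$, placed at two different points of a line and forming one scope. Here $e_1=0$, because $1$-phases can be applied locally. Also $e_2>0$, because a Fourier transform turns $\langle\omega^{xy}\rangle$ into a wire. So this layout jumps at $2$.

Lemma \ref{lm:step} takes a jump at $k$ to a jump at some $k'$ with $k<k'\leq2k$, at the cost of one dimension. After at most $d-1$ applications we reach, for the first time, a jump at a number greater than $d$. This number is at most $2d$. Thus there is a layout in $\R^d$ with
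\begin{equation}\label{eq:gap}
e_{2d}>e_d .
\end{equation}

The sequence $R_d(G_n)$ is submultiplicative. Hence $\frac1n\log R_d(G_n)$ converges to its infimum $\rho$, and we only have to show that $\rho>0$. Suppose that $\rho=0$.

Let $\psi$ be a $2d$-phase of our layout at scale $n$. Write it as $\prod_S\psi_S$, where $\psi_S$ is a $2d$-phase using only the scope $S$. A $\Z_m$-valued function of at most $2d$ digits is a sum of products of $2d$ indicators, each depending on at most one digit. So for some $B$, each $\psi_S$ arises from $G_B$ by substituting for every variable a Boolean function of at most one digit from $S$. The product of $j$ disjoint copies of $\psi_S$ arises in the same way from $G_{Bj}$.

Such a substitution turns every $\omega^P$ with $\deg P\leq d$ into a $d$-phase. As $\rho=0$ and the number of scopes is fixed, the product of $j$ disjoint copies of $\psi$ is a linear combination of $2^{o(j)}$ $d$-phases at scale $nj$. By \eqref{eq:sum},
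\[
j\exc(\psi)\leq e_d\,nj+o(j).
\]
Hence $\exc(\psi)\leq e_dn$ for every $2d$-phase $\psi$, contrary to \eqref{eq:gap}.
\end{proof}

\section{Final Remarks}

For circuits with one prime besides $p$, Theorem \ref{thm:sym} confines any nonperiodic behaviour of an easy symmetric function to the inputs of very small or very large weight. What happens there is the subject of CDH. Our reductions from $\lambda^{|x|}$ use the fact that this function has no zeros, since they cancel unwanted terms by dividing. The conjunction allows no such cancellation, and the classification theorems of \cite{IKKW22,IKK25} still need their hypothesis.

\begin{prob}
Can Theorem \ref{thm:sym} be extended to all weights outside two intervals of length $o(n)$ or less, in a form strong enough to exclude $\AND_n$?
\end{prob}

The restriction on $m$ in Theorem \ref{thm:sym} comes from Lemma \ref{lm:lambda}. There we used the indicators of affine hyperplanes over $\F_q$, whose degree is bounded modulo $q$ but not modulo other primes. For majority we could avoid them, because every $\lambda$ was available.

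\begin{prob}
Let $r$ be a prime not dividing $pm$, where $m$ is now arbitrary. Does counting modulo $r$ require $\AND_d\circ\MOD_m\circ\MOD_p$-circuits of exponential size?
\end{prob}

Finally, the proof of Lemma \ref{lm:step} passes through suprema and gives no explicit value for the exponent $\rho$.

\begin{prob}
Find explicit lower bounds for $\rho$ in terms of $d$ and $m$. How fast may $d$ grow with $n$ before Theorem \ref{thm:maj} stops giving a superpolynomial bound?
\end{prob}

\end{document}
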